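\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}

\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\ep}{\epsilon}
\newcommand{\hhalf}{\tfrac{1}{2}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Individual bounds for $L^4$-norms of holomorphic cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fourth power of the $L^4$-norm of every holomorphic Hecke cusp form of weight $k$ is $O(k^{4/13+\ep})$, which breaks the Weyl-type exponent $1/3$ of Blomer, Khan and Young. The exponent drops to $1/6$ once $O(\log\log K)$ of the forms of weight at most $K$ are set aside.
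\end{abstract}

\maketitle

\section{Introduction}

Let $B_k$ be an orthonormal basis of Hecke eigenforms for the holomorphic cusp forms of weight $k$ on $\Gamma=SL_2(\mathbb{Z})$. To $f\in B_k$ we attach $F(z)=y^{k/2}f(z)$, where $z=x+iy$ lies in the upper half plane $\HH$, so that $|F|$ is a function on $\Gamma\backslash\HH$. Holowinsky and Soundararajan \cite{holsou} showed that $|F|^2$ becomes equidistributed as $k\to\infty$. This still leaves room for $F$ to have many tall and narrow peaks, and such peaks are detected by the norms
\begin{align}
\|F\|_p=\Big(\int_{\Gamma\backslash\HH}|F(z)|^p\,\frac{dx\,dy}{y^2}\Big)^{1/p}.
\end{align}
We normalize so that $\|F\|_2=1$. Xia \cite{xia} proved that
\begin{align}
\label{xia} \|F\|_\infty=k^{1/4+o(1)},
\end{align}
from which one gets the trivial bound $\|F\|_4^4\ll k^{1/2+\ep}$.\footnote{At one point of \cite{kha} the trivial bound is quoted with exponent $1/4$. This is a misprint, and it does not affect the argument there.}

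The case $p=4$ is of special interest because $\|F\|_4^4$ is a mean value of triple product $L$-functions. Blomer, Khan and Young predicted that it agrees with the fourth moment of a complex Gaussian.

\begin{conjecture}\cite[Conjecture 1.2]{bky}\label{conj}
For $f\in B_k$ and $k\to\infty$ we have $\|F\|_4^4\to 6/\pi$.
\end{conjecture}

\noindent In this direction they proved that
\begin{align}
\label{bkybound} \|F\|_4^4\ll k^{1/3+\ep}.
\end{align}
The exponent is inherited from the Weyl bound $L(\hhalf,g)\ll k^{1/3+\ep}$ for $g\in B_{2k}$. Later progress has been on average or conditional. Khan \cite{kha} established the conjecture on average over $f\in B_k$ and $K\le k\le 2K$, and Liu \cite{liu} shortened the range of weights. Zenz \cite{zen} obtained $\|F\|_4\ll 1$ on the Generalized Riemann Hypothesis. For an individual form, (\ref{bkybound}) has remained the best unconditional estimate (cf. \cite{guoli}). Much more is now known for a Hecke Maass cusp form $\phi$ of spectral parameter $t_\phi$. Following the work of Humphries and Khan \cite{humkha}, Ki \cite{ki} proved that $\|\phi\|_4\ll t_\phi^{\ep}$, and a preprint of Zhu \cite{zhu} gives the asymptotic formula. These last two papers exploit the oscillation of the $K$-Bessel function, which has no counterpart in the Fourier expansion of a holomorphic form.

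Our first result improves (\ref{bkybound}) for every form, although we do not improve the Weyl bound.

\begin{theorem}\label{thm1}
For every $f\in B_k$ we have that
\begin{align}
\|F\|_4^4\ll k^{4/13+\ep}.
\end{align}
\end{theorem}

Our second result halves the exponent in (\ref{bkybound}), outside a very thin set of forms.

\begin{theorem}\label{thm2}
Let $\ep>0$ and $K\ge 3$. With $O_\ep(1)$ exceptions, all forms $f\in B_k$ of weight $K\le k\le K^2$ satisfy
\begin{align}
\label{three} \|F\|_4^4\le k^{1/6+\ep},\qquad \|F\|_6^6\le k^{1/2+\ep},\qquad \|F\|_1\ge k^{-\ep}.
\end{align}
In particular, among the $\asymp K^2$ forms of weight at most $K$, there are only $O_\ep(\log\log K)$ for which (\ref{three}) fails.
\end{theorem}

\noindent For comparison, (\ref{xia}) and (\ref{bkybound}) give $\|F\|_6^6\ll k^{5/6+\ep}$ and $\|F\|_1\gg k^{-1/6-\ep}$. The last two bounds in (\ref{three}) are as strong as those that interpolation would give from Conjecture \ref{conj}, and the bound for $\|F\|_1$ is optimal up to the $\ep$. Both theorems are unconditional. They fall short of the conjecture itself, and of the bound $\|F\|_4\ll k^\ep$.

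By Watson's formula we also get stronger subconvex bounds for triple product $L$-functions in which all three factors vary. The exponent $2/13$ below replaces the exponent $1/6$ of \cite[Corollary 1.5]{bky}.

\begin{corollary}\label{cor}
For $f_1\in B_k$, $f_2\in B_l$ and $g\in B_{k+l}$ we have that
\begin{align}
L(\hhalf,f_1\times f_2\times g)\ll (k+l)^{1+\ep}(kl)^{2/13}.
\end{align}
If $f_1$ and $f_2$ satisfy (\ref{three}), then $2/13$ may be replaced by $1/12$.
\end{corollary}

The proofs run as follows. Suppose that $|F|>V$ on a set $S$ of area $\sigma$. We test $F$ against the function $H$ which equals $F/|F|$ on $S$ and vanishes elsewhere, and we amplify using primes of size $N$. This leads to the sums
\begin{align}
\label{twisted} \sum_{g\in B_k}a_g(n)|\langle H,G\rangle|^2
\end{align}
for $n$ of size $N^2$, where $a_g(n)$ is the Hecke eigenvalue. On taking absolute values inside the Hecke operator and the Bergman kernel, (\ref{twisted}) is majorized by a non-negative expression of weight zero. Instead of estimating this expression by counting matrices, we use its positivity to sum smoothly over all $n$, and then expand it in Maass forms. The gain comes from the fact that only spectral parameters up to $k^{1/2}$ occur, so that the Weyl bound for their $L$-functions costs $k^{1/6}$. Up to factors of $k^\ep$, we arrive at
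\begin{align}
V^2\sigma\ll N\sigma+k^{1/6}N^{-1},
\end{align}
and taking $N$ a little smaller than $V^2$ gives $V^4\sigma\ll k^{1/6}$.

The argument fails if $a_f(p)$ is abnormally small for most primes of the relevant size. We cannot rule out such forms, but we show that their number is bounded. To reach them in Theorem \ref{thm1}, we expand $F^2$ in the basis $B_{2k}$ and amplify the forms of weight $2k$ instead. This shows that $F^2$ cannot be carried by the few forms with a very large central value, unless it is carried by an exceptional form $G$, in which case $\|F\|_4\ll\|G\|_4$. We may then repeat the argument with $G$. Since exceptional forms cannot occur in many of the weights $2k,4k,8k,\ldots$, the process ends after a bounded number of steps.

Amplification was brought to the study of norms by Iwaniec and Sarnak \cite{iwasar}. It has been applied to restriction and $L^p$-norms of Maass forms by Marshall \cite{mar} and by Hou and Huang \cite{houhua}, who count Hecke returns by Diophantine arguments. Our use of a smooth majorant, and of powers of Dirichlet polynomials, is modeled on the theory of large values \cite[Chapter 7]{mon}. Forms with an abnormal symmetric square are also removed in \cite{kha}, where the exceptional set may have the size of a small power of $k$.

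{\bf Notation.} The letter $\ep$ stands for an arbitrarily small positive number whose value may change from line to line. From Section 2 onwards, $0<\delta<1/10$ is fixed. Implied constants may depend on $\ep$ and $\delta$, and $k$ and $K$ are assumed to be large in terms of them. The letters $p$ and $q$ denote primes in sums. We write $\cF$ for the standard fundamental domain. Areas, norms and inner products are taken with respect to $dx\,dy/y^2$. We fix a smooth function $w\ge 0$, supported on $[\frac12,5]$ and at least $1$ on $[1,4]$, with Mellin transform $\tilde w$.

\subsection{$L$-functions}

The normalized Hecke eigenvalues $a_f(n)$ of $f\in B_k$ are real. They satisfy Deligne's bound $|a_f(n)|\le\tau(n)$ and the relations
\begin{align}
\label{hecke} a_f(m)a_f(n)=\sum_{d|(m,n)}a_f\Big(\frac{mn}{d^2}\Big).
\end{align}
We have $L(1,\sym f)=k^{o(1)}$ by \cite{hofloc}. For $f_1\in B_k$, $f_2\in B_l$ and $g\in B_{k+l}$, Watson's formula \cite[Theorem 3]{wat}, as made explicit in \cite[Section 2.3]{bky}, reads
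\begin{align}
\label{watson} |\langle F_1F_2,G\rangle|^2=\frac{\pi^3}{2(k+l-1)}\,\frac{L(\hhalf,f_1\times f_2\times g)}{L(1,\sym f_1)L(1,\sym f_2)L(1,\sym g)}.
\end{align}

\begin{lemma}\label{moments}
For $f\in B_k$ and $W\ge 1$ we have that
\begin{align}
\sum_{\substack{g\in B_{2k}\\ L(1/2,g)\le W}}|\langle F^2,G\rangle|^2\ll Wk^\ep,\qquad \sum_{\substack{g\in B_{2k}\\ L(1/2,g)>W}}1\ll \frac{k^{1+\ep}}{W^3}.
\end{align}
\end{lemma}
\proof
We have $L(\hhalf,f\times f\times g)=L(\hhalf,g)L(\hhalf,\sym f\times g)$, and both factors are non-negative \cite{kohzag,lap}. The first bound follows from (\ref{watson}) and the estimate
\begin{align}
\sum_{g\in B_{2k}}\frac{L(\hhalf,\sym f\times g)}{L(1,\sym g)}\ll k^{1+\ep}
\end{align}
of \cite[Theorem 1.4]{bky}. The second follows from Peng's estimate \cite{pen} (see also \cite{fro,you})
\begin{align}
\sum_{g\in B_{2k}}L(\hhalf,g)^3\ll k^{1+\ep}.
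\end{align}
\endproof

\begin{lemma}\label{rankin}
There is an absolute constant $C$ with the following property. If $f$ and $g$ are distinct elements of $\bigcup_{k\le K^2}B_k$, then $L(s,\sym f\times\sym g)$ is entire, and is $O((K|s|)^C)$ for $\Re(s)\ge 3/4$.
\end{lemma}
\proof
The two symmetric square lifts are self-dual cusp forms on $GL(3)$ with trivial central character \cite{geljac}. If they were equal, then $g$ would be a character twist of $f$ by \cite[Theorem 4.1.2]{ram}, which at level one forces $f=g$. So the Rankin--Selberg $L$-function is entire. Its Satake parameters have modulus one and its gamma factors have parameters $O(K^2)$, so the estimate follows from the convexity bound \cite[Chapter 5]{iwakow}.
\endproof

We also need to know that $F$ has little mass high in the cusp.

\begin{lemma}\label{cusp}
For $f\in B_k$ and $Y\ge 1$ we have that
\begin{align}
\int_Y^\infty\int_0^1|F(z)|^2\,\frac{dx\,dy}{y^2}\ll\frac{k^\ep}{Y},\qquad \int_{\cF}|F(z)|^2y^{1/2}\,\frac{dx\,dy}{y^2}\ll k^\ep.
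\end{align}
\end{lemma}
\proof
We have $f(z)=\rho\sum_{n\ge1}a_f(n)(4\pi n)^{(k-1)/2}e^{2\pi inz}$, where $|\rho|^{-2}=\Gamma(k)L(1,\sym f)/2\pi^2$. By Parseval's identity and Deligne's bound, the first integral equals
\begin{align}
|\rho|^2\int_0^\infty v^{k-2}e^{-v}\sum_{n\le v/4\pi Y}a_f(n)^2\,dv\ll\frac{|\rho|^2\,\Gamma(k+\ep)}{Y}\ll\frac{k^\ep}{Y}.
\end{align}
The second estimate follows by a dyadic decomposition.
\endproof

\subsection{The Bergman kernel}

For a function $H$ on $\HH$ of period one, put
\begin{align}
\label{Tn} T_nH(z)=\frac{1}{\sqrt n}\sum_{ad=n}\ \sum_{b\bmod d}H\Big(\frac{az+b}{d}\Big).
\end{align}
Then $T_nG=a_g(n)G$ for $g\in B_k$. The same formula defines the Hecke operators on functions on $\Gamma\backslash\HH$, and these obey the relations (\ref{hecke}). We say that a measurable function $H$ has weight $k$ if it transforms under $\Gamma$ like $F$, that is $H(\gamma z)=(cz+d)^k|cz+d|^{-k}H(z)$. For a bounded function $U$ on $\Gamma\backslash\HH$, define
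\begin{align}
\cK U(z)=\frac{k-1}{4\pi}\int_{\HH}\Big(1+\frac{|z-z'|^2}{4yy'}\Big)^{-k/2}U(z')\,\frac{dx'dy'}{y'^2}.
\end{align}
If $U\ge0$, then $\langle T_n\cK U,U\rangle\ge0$ for every $n$. The next inequality is the basis of the paper.

\begin{lemma}\label{majorant}
Let $H$ be a bounded function of weight $k$ and let $U=|H|$. For every $n\ge1$ we have that
\begin{align}
\Big|\sum_{g\in B_k}a_g(n)|\langle H,G\rangle|^2\Big|\le\langle T_n\cK U,U\rangle.
\end{align}
\end{lemma}
\proof
The projection $PH=\sum_{g\in B_k}\langle H,G\rangle G$ is given by the Bergman kernel \cite[Sections 6.2--6.3]{miy}:
\begin{align}
PH(z)=\frac{k-1}{4\pi}\int_{\HH}\Big(\frac{2i\sqrt{yy'}}{z-\overline{z'}}\Big)^{k}H(z')\,\frac{dx'dy'}{y'^2}.
\end{align}
Since $|z-\overline{z'}|^2=|z-z'|^2+4yy'$, we get $|PH|\le\cK U$. The coefficients in (\ref{Tn}) are positive, so $|T_nPH|\le T_n\cK U$. It remains to note that the sum over $g$ equals $\langle T_nPH,H\rangle$.
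\endproof

The operator $\cK$ multiplies a Laplace eigenfunction of eigenvalue $\frac14+t^2$ by the Selberg transform $\kappa(t)$ of its kernel.

\begin{lemma}\label{selberg}
We have $0<\kappa(i/2)\le 3$, and for real $t$ we have that
\begin{align}
\label{kappa} 0<\kappa(t)\le 3\Big(1+\frac{t^2}{4k}\Big)^{-2}.
\end{align}
\end{lemma}
\proof
For the kernel $(1+u)^{-s}$, the recipe in \cite[(1.62)]{iwa} asks for the Fourier transform of $2B(\hhalf,s-\hhalf)\cosh(r/2)^{1-2s}$, where $B$ is the beta function. This transform is $4\pi\Gamma(s-\hhalf+it)\Gamma(s-\hhalf-it)\Gamma(s)^{-2}$. Thus
\begin{align}
\kappa(t)=(k-1)\frac{\Gamma(\frac{k-1}{2}+it)\Gamma(\frac{k-1}{2}-it)}{\Gamma(\frac k2)^2}=\kappa(0)\prod_{m\ge0}\Big(1+\frac{t^2}{(m+\frac{k-1}{2})^2}\Big)^{-1}.
\end{align}
In particular $\kappa(0)\le\kappa(i/2)=2(k-1)/(k-2)\le3$. For real $t$, the first $k/2$ factors show that the product is at most $(1+t^2/k^2)^{-k/2}\le(1+t^2/4k)^{-2}$.
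\endproof

\subsection{Maass forms}

Let $\phi$ run over an orthonormal basis of Hecke Maass cusp forms for $\Gamma$, together with the Eisenstein series $E_t=E(\cdot,\hhalf+it)$ for real $t$. We write $\int d\phi$ for the sum over the cusp forms plus $\frac{1}{4\pi}\int dt$. The spectral parameter $t_\phi$ and the Hecke eigenvalues $a_\phi(n)$ are real, and the $a_\phi(n)$ satisfy (\ref{hecke}). For $\phi=E_t$ we have $t_\phi=t$ and $L(s,\phi)=\sum_n a_\phi(n)n^{-s}=\zeta(s+it)\zeta(s-it)$.

In this subsection $U$ is a bounded, non-negative function on $\Gamma\backslash\HH$. The spectral theorem \cite[Chapters 7--8]{iwa} gives $\int|\langle U,\phi\rangle|^2d\phi\le\|U\|_2^2$ and
\begin{align}
\label{spectral} \langle T_n\cK U,U\rangle=\frac{3}{\pi}\kappa\Big(\frac i2\Big)\frac{\sigma_1(n)}{\sqrt n}\|U\|_1^2+\int\kappa(t_\phi)a_\phi(n)|\langle U,\phi\rangle|^2\,d\phi,
\end{align}
where $\sigma_1(n)$ is the sum of the divisors of $n$. We estimate averages of (\ref{spectral}) over $n$ in two ways. The first applies to an unweighted sum.

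\begin{lemma}\label{smooth}
Let $1\le N\le k$, and suppose that $U$ vanishes at the points of $\cF$ with $y>N$. Then
\begin{align}
\sum_{N^2<n\le4N^2}\langle T_n\cK U,U\rangle\ll k^\ep\Big(N^3\|U\|_1^2+\min\big(Nk^{1/6},k^{1/2}\big)\|U\|_2^2\Big).
\end{align}
\end{lemma}
\proof
By positivity we may sum over all $n$ with the weight $w(n/N^2)$. The first term of (\ref{spectral}) then contributes $O(N^3\|U\|_1^2)$. In the second term we meet
\begin{align}
D_\phi=\sum_{n\ge1}a_\phi(n)w\Big(\frac{n}{N^2}\Big)=\frac{1}{2\pi i}\int_{(2)}L(s,\phi)\tilde w(s)N^{2s}\,ds.
\end{align}
On the line $\Re(s)=\hhalf$ we have $L(s,\phi)\ll(1+|t_\phi|+|s|)^{1/3+\ep}$. For cusp forms this is the theorem of Jutila and Motohashi \cite[(1.1)]{jutmot}, and for Eisenstein series it is the Weyl bound for $\zeta(s)$. On the line $\Re(s)=0$ we have the convexity bound $L(s,\phi)\ll(1+|t_\phi|+|s|)^{1+\ep}$. Moving the contour to one line or the other, we get that
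\begin{align}
\label{Dphi} D_\phi\ll\min\big(N(1+|t_\phi|)^{1/3+\ep},(1+|t_\phi|)^{1+\ep}\big)+R_\phi,
\end{align}
where $R_\phi=0$ for cusp forms and $R_\phi=N^2\log(2N)(1+|t|)^{-4}$ for $\phi=E_t$. When $|t|>1$, the term $R_\phi$ accounts for the residues $\zeta(1\pm2it)\tilde w(1\pm it)N^{2\pm2it}$. When $|t|\le1$, it is the trivial bound for $D_\phi$.

By (\ref{kappa}) we have $\kappa(t)(1+|t|)^\theta\ll k^{\theta/2}$ for $0\le\theta\le4$. So the minimum in (\ref{Dphi}) contributes $O(k^\ep\min(Nk^{1/6},k^{1/2})\|U\|_2^2)$. For $z\in\cF$ and $T\ge1$ we have $\int_{-T}^T|E_t(z)|^2dt\ll T^2+Ty$ by \cite[Proposition 7.2]{iwa}. Hence, by the Cauchy--Schwarz inequality,
\begin{align}
\int_{-\infty}^{\infty}\frac{|\langle U,E_t\rangle|^2}{(1+|t|)^4}\,dt\ll\|U\|_1\int_{\cF}U(z)\,y\,\frac{dx\,dy}{y^2}\le N\|U\|_1^2.
\end{align}
Thus $R_\phi$ contributes $O(k^\ep N^3\|U\|_1^2)$.
\endproof

The second estimate allows arbitrary coefficients. Put
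\begin{align}
\Lambda(U)=\|U\|_{4/3}+\int_{\cF}U(z)\,y^{1/2}\,\frac{dx\,dy}{y^2}.
\end{align}

\begin{lemma}\label{sieve}
Let $r\ge2$ be a fixed integer and $k^{1/r}\le X\le k$. For real numbers $(x_n)_{n\le X}$, write $\|x\|^2=\sum x_n^2$. Then
\begin{align}
\label{sieveline} \int\kappa(t_\phi)\Big(\sum_{n\le X}x_na_\phi(n)\Big)^2|\langle U,\phi\rangle|^2\,d\phi\ll_r k^\ep X\|x\|^2\Lambda(U)^{2/r}\|U\|_2^{2-2/r}.
\end{align}
\end{lemma}
\proof
We first claim that
\begin{align}
\label{kibound} \langle U,\phi\rangle\ll(1+|t_\phi|)^\ep\Lambda(U).
\end{align}
For cusp forms this follows from H\"older's inequality and Ki's bound $\|\phi\|_4\ll t_\phi^\ep$ \cite[Theorem 1]{ki}. For $E_t$, we remove the constant term, which is at most $2y^{1/2}$, from the part of $\cF$ with $y>2$. What remains has $L^4$-norm $O((1+|t|)^\ep)$, by the work of Spinu \cite{spi} and Humphries \cite{hum}. This gives (\ref{kibound}). Writing $r'=r/(r-1)$, we deduce that
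\begin{align}
\label{holder1} \int\kappa(t_\phi)|\langle U,\phi\rangle|^{2r'}\,d\phi\ll k^\ep\Lambda(U)^{2/(r-1)}\|U\|_2^2.
\end{align}

Next, by (\ref{hecke}), the product of $\sum x_na_\phi(n)$ and $\sum x'_na_\phi(n)$ is $\sum x''_\ell a_\phi(\ell)$, where $x''_\ell=\sum_{mn=\ell}\sum_dx_{dm}x'_{dn}$. If both sums have length at most a fixed power of $k$, then the divisor bound and the Cauchy--Schwarz inequality give
\begin{align}
\|x''\|^2\ll k^\ep\sum_{m,n}\Big(\sum_dx_{dm}^2\Big)\Big(\sum_dx_{dn}'^{\,2}\Big)\ll k^\ep\|x\|^2\|x'\|^2.
\end{align}
By induction, $(\sum x_na_\phi(n))^r=\sum_{n\le X^r}y_na_\phi(n)$ with $\|y\|^2\ll k^\ep\|x\|^{2r}$. The spectral large sieve \cite[Theorem 2]{desiwa} states that for $T\ge1$,
\begin{align}
\int_{|t_\phi|\le T}\Big|\sum_{n\le X^r}y_na_\phi(n)\Big|^2d\phi\ll(TX)^\ep(T^2+X^r)\|y\|^2.
\end{align}
Here we have removed the harmonic weights at the cost of $T^\ep$, except for the Eisenstein series with $|t|\le1$, for which the bound is trivial. By (\ref{kappa}) and $X^r\ge k$, we get that
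\begin{align}
\label{holder2} \int\kappa(t_\phi)\Big(\sum_{n\le X}x_na_\phi(n)\Big)^{2r}d\phi\ll k^\ep X^r\|x\|^{2r}.
\end{align}
Now (\ref{sieveline}) follows from (\ref{holder1}), (\ref{holder2}) and H\"older's inequality.
\endproof

\section{Exceptional forms}

We call a real number $N\ge2$ \emph{admissible} for $f$ if
\begin{align}
\label{admissible} \sum_{N<p\le2N}a_f(p)^2\ge\frac14\sum_{N<p\le2N}1.
\end{align}
We call $f\in B_k$ \emph{regular} if every interval $[x,xk^\delta]$ with $k^\delta\le x\le k$ contains a number that is admissible for $f$, and \emph{exceptional} otherwise. On the Riemann Hypothesis for $L(s,\sym f)$, every form of large weight is regular. Unconditionally we have

\begin{proposition}\label{few}
The number of exceptional forms of weight $K\le k\le K^2$ is bounded in terms of $\delta$ alone.
\end{proposition}

It is essential for Theorem \ref{thm1} that no power of $\log K$ is lost here. The proposition rests on a log-free large sieve estimate of the kind introduced by Gallagher \cite{gal} and developed for $GL(n)$ by Thorner and Zaman \cite{thozam}. We give a direct proof of the case we need, treating the sieve weights as in \cite[Appendix D]{gretao}.

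\begin{lemma}\label{logfree}
Fix $0<\alpha<\beta$ and $c>0$, and let $\cP$ be a set of primes in $(K^\alpha,K^\beta]$. The number $J$ of forms $f$ of weight at most $K^2$ such that
\begin{align}
\label{bias} \Big|\sum_{p\in\cP}\frac{a_f(p^2)}{p}\Big|\ge c
\end{align}
is bounded in terms of $\alpha$, $\beta$ and $c$.
\end{lemma}
\proof
Implied constants in this proof may depend on $\alpha,\beta,c$, and $K$ is large in terms of these. The letters $f$ and $g$ run over the forms satisfying (\ref{bias}). Put $b_f(n)=\mu(n)^2a_f(n^2)$. With $C$ as in Lemma \ref{rankin}, fix an even integer $r$ such that $r\alpha/4\ge2\alpha+C+1$. Let $\cN$ be the set of products of $r$ distinct primes of $\cP$. Since $\sum_{p\in\cP}1/p\ll1$ and $|b_f(p)|\le3$, we have that
\begin{align}
c^r\le\Big(\sum_{p\in\cP}\frac{b_f(p)}{p}\Big)^r=r!\sum_{n\in\cN}\frac{b_f(n)}{n}+O(K^{-\alpha}).
\end{align}
We sum over $f$ and apply the Cauchy--Schwarz inequality. As $\sum_{n\in\cN}1/n\ll1$, we get that
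\begin{align}
\label{Jsq} J^2\ll\sum_{n\in\cN}\frac1n\Big(\sum_fb_f(n)\Big)^2.
\end{align}

Let $D=K^\alpha$, and let $\chi$ be a smooth real function supported on $[-1,1]$ with $\chi(0)=1$. Define
\begin{align}
\nu(n)=\Big(\sum_{d|n}\mu(d)\chi\Big(\frac{\log d}{\log D}\Big)\Big)^2,\qquad \Omega(n)=\sum_Xw\Big(\frac nX\Big),
\end{align}
where $X$ runs over the powers of $2$ in $[\frac12K^{r\alpha},K^{r\beta}]$. Both functions are non-negative, and on $\cN$ we have $\nu=1$ and $\Omega\ge1$. So (\ref{Jsq}) gives
\begin{align}
\label{Rfg} J^2\ll\sum_{f,g}R(f,g),\qquad R(f,g)=\sum_{n\ge1}\frac{b_f(n)b_g(n)\nu(n)\Omega(n)}{n}.
\end{align}

Suppose first that $f=g$. Write $\chi(v)=\int\psi(\xi)e^{iv\xi}d\xi$, with $\psi$ a Schwartz function. The sum over $d$ in $\nu(n)$ equals $\int\psi(\xi)\prod_{p|n}(1-p^{i\xi/\log D})\,d\xi$, so that
\begin{align}
\nu(n)\ll\int_{-\infty}^\infty|\psi(\xi)|\prod_{p|n}\min\Big(2,\frac{|\xi|\log p}{\log D}\Big)^2d\xi.
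\end{align}
The function $\Omega$ is bounded and is supported on $n\le5K^{r\beta}$. Therefore
\begin{align}
R(f,f)\ll\int_{-\infty}^\infty|\psi(\xi)|\exp\Big(9\sum_{p\le5K^{r\beta}}\frac1p\min\Big(2,\frac{|\xi|\log p}{\log D}\Big)^2\Big)d\xi.
\end{align}
By Mertens' estimates, the primes $p\le D^{1/(1+|\xi|)}$ contribute $O(1)$ to the sum, and the other primes contribute at most $4\log(1+|\xi|)+O(1)$. The exponential is thus $O((1+|\xi|)^{36})$, and $R(f,f)\ll1$.

Now suppose that $f\ne g$. For squarefree $d$, a comparison of Euler products shows that
\begin{align}
\sum_{d|n}\frac{b_f(n)b_g(n)}{n^s}=L(s,\sym f\times\sym g)H_d(s),
\end{align}
where $H_d(s)$ is holomorphic and bounded for $\Re(s)\ge3/4$, uniformly in $d$, $f$ and $g$. Indeed its Euler factors are $1+O(p^{-3/2})$ for $p\nmid d$ and $O(p^{-3/4})$ for $p|d$. By Mellin inversion and Lemma \ref{rankin}, we get that
\begin{align}
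\sum_{d|n}\frac{b_f(n)b_g(n)}{n}w\Big(\frac nX\Big)\ll K^CX^{-1/4}.
\end{align}
Expanding the square in $\nu(n)$ produces at most $D^2$ such sums for each $X$. Hence $R(f,g)\ll K^{2\alpha+C-r\alpha/4}\le K^{-1}$.

Returning to (\ref{Rfg}), we have $J^2\ll J+J^2/K$, and so $J\ll1$.
\endproof

\proof[Proof of Proposition \ref{few}]
Let $f$ be exceptional of weight $K\le k\le K^2$. There is an interval $[x,xK^\delta]$, with $K^\delta\le x\le K^2$, in which no number is admissible for $f$. It contains $[K^\alpha,K^\beta]$, where $\alpha=m\delta/2$ and $\beta=(m+1)\delta/2$ for some integer $2\le m\le4/\delta+1$. For each $N$ in this interval, the failure of (\ref{admissible}) implies that
\begin{align}
\sum_{N<p\le2N}\frac{a_f(p^2)}{p}=\sum_{N<p\le2N}\frac{a_f(p)^2-1}{p}\le-\frac12\sum_{N<p\le2N}\frac1p.
\end{align}
Let $h$ be the largest integer with $2^hK^\alpha\le K^\beta$, and let $\cP$ be the set of primes in $(K^\alpha,2^hK^\alpha]$. Summing over $N=2^jK^\alpha$ for $0\le j<h$, we see that $f$ satisfies (\ref{bias}) with $c=\frac13\log(\beta/\alpha)$. The set $\cP$ depends only on $m$ and $K$. So the proposition follows on applying Lemma \ref{logfree} for each $m$.
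\endproof

\section{Regular forms}

Theorem \ref{thm2} follows from Proposition \ref{few} and the next result, on taking $\delta$ small in terms of $\ep$. For its last assertion, we cover the weights up to $K$ by $O(\log\log K)$ intervals of the form $[K',K'^2]$.

\begin{proposition}\label{regular}
If $f\in B_k$ is regular, then
\begin{align}
\|F\|_4^4\ll k^{1/6+8\delta},\qquad\|F\|_6^6\ll k^{1/2+8\delta},\qquad\|F\|_1\gg k^{-2\delta}.
\end{align}
\end{proposition}

We begin with the amplification step.

\begin{lemma}\label{amplify}
Let $N$ be admissible for $f\in B_k$. Let $H$ be a bounded function of weight $k$ and let $U=|H|$. Then
\begin{align}
\label{ampline} |\langle H,F\rangle|^2\ll\frac{\log^2N}{N^2}\sum_{N<p,q\le2N}\langle T_pT_q\cK U,U\rangle.
\end{align}
\end{lemma}
\proof
For $g\in B_k$ put $A(g)=\sum_{N<p\le2N}a_f(p)a_g(p)$. By (\ref{admissible}) we have $A(f)\gg N/\log N$. By positivity and Deligne's bound,
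\begin{align}
A(f)^2|\langle H,F\rangle|^2&\le\sum_{g\in B_k}A(g)^2|\langle H,G\rangle|^2\\
\nonumber&\le4\sum_{N<p,q\le2N}\Big|\sum_{g\in B_k}a_g(p)a_g(q)|\langle H,G\rangle|^2\Big|.
\end{align}
The product $a_g(p)a_g(q)$ equals $a_g(pq)$ if $p\ne q$ and $a_g(p^2)+a_g(1)$ if $p=q$, and the same identities hold for $T_pT_q$. So (\ref{ampline}) follows from Lemma \ref{majorant}.
\endproof

The upper bounds in Proposition \ref{regular} come from an estimate for the area of the set on which $F$ is large.

\begin{lemma}\label{level}
If $f\in B_k$ is regular and $V\ge k^{2\delta}$, then
\begin{align}
\label{levelline} \vol\{z\in\cF:|F(z)|>V\}\ll k^{7\delta}\min\Big(\frac{k^{1/6}}{V^4},\frac{k^{1/2}}{V^6}\Big).
\end{align}
\end{lemma}
\proof
By (\ref{xia}) we may assume that $V\le k^{1/4+\delta}$. As $f$ is regular, there is an admissible $N$ with
\begin{align}
\label{chooseN} V^2k^{-3\delta}\le N\le V^2k^{-2\delta}.
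\end{align}
In particular $N\le k^{1/2}$. Let $S$ be the set of $z\in\cF$ with $|F(z)|>V$ and $y\le N$, and let $\sigma=\vol(S)$. Let $H$ equal $F/|F|$ on the $\Gamma$-translates of $S$ and vanish elsewhere. This is a function of weight $k$, and with $U=|H|$ we have that
\begin{align}
\langle H,F\rangle\ge V\sigma,\qquad\|U\|_1=\|U\|_2^2=\sigma.
\end{align}
Since $\langle\cK U,U\rangle\le3\|U\|_2^2$, the sum in (\ref{ampline}) is at most
\begin{align}
3N\sigma+2\sum_{N^2<n\le4N^2}\langle T_n\cK U,U\rangle.
\end{align}
We have $N\le\min(Nk^{1/6},k^{1/2})$, so Lemmas \ref{amplify} and \ref{smooth} give
\begin{align}
V^2\sigma^2\ll k^\delta N\sigma^2+k^\delta\min\Big(\frac{k^{1/6}}{N},\frac{k^{1/2}}{N^2}\Big)\sigma.
\end{align}
By (\ref{chooseN}), the first term on the right hand side is at most $k^{-\delta}V^2\sigma^2$ and can be absorbed into the left hand side. Thus
\begin{align}
\label{sigmabound} \sigma\ll\frac{k^\delta}{V^2}\min\Big(\frac{k^{1/6}}{N},\frac{k^{1/2}}{N^2}\Big).
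\end{align}
By Lemma \ref{cusp}, the points with $|F(z)|>V$ and $y>N$ have area $O(k^\delta V^{-2}N^{-1})$, which is also within the bound (\ref{sigmabound}). Inserting $N\ge V^2k^{-3\delta}$ completes the proof.
\endproof

\proof[Proof of Proposition \ref{regular}]
The set on which $|F|\le k^{2\delta}$ contributes at most $k^{4\delta}$ to $\|F\|_4^4$ and at most $k^{8\delta}$ to $\|F\|_6^6$. By (\ref{xia}), the rest of $\cF$ is covered by $O(\log k)$ sets of the form $V<|F|\le2V$ with $V\ge k^{2\delta}$. Applying Lemma \ref{level} to each of them gives the first two bounds.

For the third bound, let $V=k^{2\delta}$. Let $H$ equal $F$ where $|F|>V$ and vanish elsewhere, and let $U=|H|$. Since $\|F\|_2=1$, we have that
\begin{align}
\langle H,F\rangle=\|U\|_2^2\le1,\qquad\|U\|_1\le V^{-1},\qquad\|U\|_{4/3}\le V^{-1/2}.
\end{align}
The inequality $U\le|F|^2/V$ and Lemma \ref{cusp} now give $\Lambda(U)\ll k^\ep V^{-1/2}$. Choose an admissible $N\in[k^\delta,k^{2\delta}]$. By (\ref{spectral}), the sum in (\ref{ampline}) equals
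\begin{align}
\int\kappa(t_\phi)\Big(\sum_{N<p\le2N}a_\phi(p)\Big)^2|\langle U,\phi\rangle|^2\,d\phi+O(N^3\|U\|_1^2).
\end{align}
We apply Lemma \ref{sieve} with $X=2N$ and $r=\lceil1/\delta\rceil$. Together with Lemma \ref{amplify}, this gives
\begin{align}
\|U\|_2^4\ll k^\ep\big(V^{-1/r}+NV^{-2}\big)\ll k^{\ep-2\delta/r}.
\end{align}
Taking $\ep<\delta/r$, we find that $\|U\|_2^2\le\hhalf$. So at least half of the mass of $|F|^2$ lies in the set where $|F|\le V$, and therefore $V\|F\|_1\ge\hhalf$.
\endproof

\section{All forms}

Now let $f\in B_k$ be arbitrary. Since $f^2$ is a cusp form of weight $2k$, we have that
\begin{align}
\label{parseval} Q:=\|F\|_4^4=\sum_{g\in B_{2k}}c_g,\qquad c_g:=|\langle F^2,G\rangle|^2.
\end{align}
By the Cauchy--Schwarz inequality and (\ref{xia}), we have $1\ll Q\ll k$. We first show that the sum cannot be concentrated on a few regular forms.

\begin{lemma}\label{spread}
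We have that
\begin{align}
\sum_{\substack{g\in B_{2k}\\ g\ \mathrm{regular}}}c_g^2\ll k^{3\delta}\big(k^{1/2}+Q^{7/4}\big).
\end{align}
\end{lemma}
\proof
We apply the results of Section 1 in weight $2k$, with $H=F^2$ and $U=|F|^2$. Thus $\|U\|_1=1$ and $\|U\|_2^2=Q$. By H\"older's inequality we have $\|U\|_{4/3}\le Q^{1/4}$, and so Lemma \ref{cusp} gives $\Lambda(U)\ll k^\ep Q^{1/4}$.

Let $X=4k^{1/2}$, and for $n\le X$ let $x_n$ denote the integral in (\ref{spectral}). Then
\begin{align}
\|x\|^2=\int\kappa(t_\phi)\Big(\sum_{n\le X}x_na_\phi(n)\Big)|\langle U,\phi\rangle|^2\,d\phi.
\end{align}
By the Cauchy--Schwarz inequality and Lemma \ref{sieve} with $r=2$, we get that
\begin{align}
\|x\|^4\ll k^\ep X\|x\|^2\Lambda(U)\|U\|_2^3\ll k^\ep X\|x\|^2Q^{7/4}.
\end{align}
The first term of (\ref{spectral}) is $O(n^{1/2+\ep})$. Hence Lemma \ref{majorant} gives
\begin{align}
\label{meansquare} \sum_{n\le X}\Big(\sum_{g\in B_{2k}}c_ga_g(n)\Big)^2\le\sum_{n\le X}\langle T_n\cK U,U\rangle^2\ll k^{1+\ep}+k^{1/2+\ep}Q^{7/4}.
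\end{align}

Let $p$ and $q$ run over the primes up to $2k^{1/4}$, and consider
\begin{align}
\label{gram} \Sigma=\sum_{p,q}\Big(\sum_{g\in B_{2k}}c_ga_g(p)a_g(q)\Big)^2=\sum_{g,g'\in B_{2k}}c_gc_{g'}\Big(\sum_pa_g(p)a_{g'}(p)\Big)^2.
\end{align}
In the first expression, the terms with $p\ne q$ contribute at most twice the left hand side of (\ref{meansquare}). The terms with $p=q$ contribute $O(k^{1/4}Q^2)$ by Deligne's bound, and this is $O(k^{1/2}Q^{7/4})$ because $Q\ll k$. Thus
\begin{align}
\Sigma\ll k^{1/2+\ep}\big(k^{1/2}+Q^{7/4}\big).
\end{align}
In the second expression every term is non-negative, so we may keep only those with $g=g'$ regular. Such a form has an admissible $N$ in $[k^{1/4}(2k)^{-\delta},k^{1/4}]$, so that $\sum_pa_g(p)^2\gg k^{1/4-\delta}/\log k$. The lemma follows.
\endproof

Let $M(k)$ be the maximum of $\|F\|_4^4$ over $f\in B_k$, and let $M^*(k)$ be the maximum over the exceptional $f\in B_k$. We set $M^*(k)=0$ if there are no exceptional forms of weight $k$.

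\begin{lemma}\label{doubling}
We have that
\begin{align}
\label{recursion} M(k)\ll k^{4/13+16\delta}+M^*(2k).
\end{align}
\end{lemma}
\proof
Let $f\in B_k$ and $W=k^{4/13}$. We divide the sum in (\ref{parseval}) into three parts,
\begin{align}
Q=Q_1+Q_2+Q_3.
\end{align}
Here $Q_1$ contains the forms with $L(\hhalf,g)\le W$, $Q_2$ contains the regular forms with $L(\hhalf,g)>W$, and $Q_3$ contains the exceptional forms with $L(\hhalf,g)>W$.

By Lemma \ref{moments} we have $Q_1\ll k^{4/13+\ep}$, and there are $O(k^{1/13+\ep})$ terms in $Q_2$. The Cauchy--Schwarz inequality and Lemma \ref{spread} then give
\begin{align}
\label{Q2} Q_2\ll k^{1/26+2\delta}\big(k^{1/4}+Q^{7/8}\big).
\end{align}
By Proposition \ref{few} there are $O(1)$ terms in $Q_3$. For each of them, H\"older's inequality gives
\begin{align}
\label{holder} c_g\le\|F\|_2^2\|F\|_4^2\|G\|_4^2,
\end{align}
so that $Q_3\ll Q^{1/2}M^*(2k)^{1/2}$. Since $\frac{1}{26}+\frac14<\frac{4}{13}$, we have shown that
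\begin{align}
Q\ll k^{4/13+2\delta}+k^{1/26+2\delta}Q^{7/8}+Q^{1/2}M^*(2k)^{1/2}.
\end{align}
Whichever of the three terms is the largest, we get $Q\ll k^{4/13+16\delta}+M^*(2k)$.
\endproof

\proof[Proof of Theorem \ref{thm1}]
Let $J=J(\delta)$ be an integer bound for the number of exceptional forms in Proposition \ref{few}, and suppose that $k\ge2^{J+1}$. The $J+1$ weights
\begin{align}
2k,\ 4k,\ \ldots,\ 2^{J+1}k
\end{align}
all lie in $[k,k^2]$, so at least one of them has no exceptional form. Thus $M^*(2^jk)=0$ for some $1\le j\le J+1$. We apply (\ref{recursion}) in the weights $k,2k,\ldots,2^{j-1}k$, using $M^*\le M$ at each intermediate step. The number of steps and the implied constant in each step depend only on $\delta$. Hence
\begin{align}
M(k)\ll k^{4/13+16\delta}.
\end{align}
As $\delta$ may be taken arbitrarily small, the theorem is proved.
\endproof

\proof[Proof of Corollary \ref{cor}]
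By Bessel's inequality and the Cauchy--Schwarz inequality, we have $|\langle F_1F_2,G\rangle|^2\le\|F_1\|_4^2\|F_2\|_4^2$. We insert this in (\ref{watson}), and apply Theorem \ref{thm1} or (\ref{three}).
\endproof

\noindent{\bf Remark.} The $L^4$ bounds for Maass forms and Eisenstein series enter only through Lemma \ref{sieve}. They are not used for the two upper bounds in Theorem \ref{thm2}, and they are not needed to get below the exponent $1/3$. Indeed, by (\ref{holder}) and the first bound of Proposition \ref{regular}, we may replace (\ref{Q2}) by $Q_2\ll k^{13/12+5\delta}W^{-3}Q^{1/2}$ for any $W\ge1$. With $W=k^{13/42}$, the rest of the argument gives $\|F\|_4^4\ll k^{13/42+\ep}$ for every $f\in B_k$.

\begin{thebibliography}{99}

\bibitem{bky}
Valentin Blomer, Rizwanur Khan, and Matthew Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. \textbf{162} (2013), no.~14, 2609--2644.

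\bibitem{desiwa}
Jean-Marc Deshouillers and Henryk Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982), 219--288.

\bibitem{fro}
Dmitry Frolenkov, \emph{The cubic moment of automorphic $L$-functions in the weight aspect}, J. Number Theory \textbf{207} (2020), 247--281.

\bibitem{gal}
Patrick Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{geljac}
Stephen Gelbart and Herv\'e Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 471--542.

\bibitem{gretao}
Ben Green and Terence Tao, \emph{Linear equations in primes}, Ann. of Math. (2) \textbf{171} (2010), 1753--1850.

\bibitem{guoli}
Chengliang Guo and Liangxun Li, \emph{On the $L^6$-norm of holomorphic Hecke eigenforms}, arXiv:2608.02234.

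\bibitem{hofloc}
Jeffrey Hoffstein and Paul Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. (2) \textbf{140} (1994), 161--181, with an appendix by Dorian Goldfeld, Jeffrey Hoffstein and Daniel Lieman.

\bibitem{holsou}
Roman Holowinsky and Kannan Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. (2) \textbf{172} (2010), no.~2, 1517--1528.

\bibitem{houhua}
Jiaqi Hou and Xiaoqi Huang, \emph{$L^q$-norm bounds for arithmetic eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.

\bibitem{hum}
Peter Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. \textbf{371} (2018), 1497--1543.

\bibitem{humkha}
Peter Humphries and Rizwanur Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.

\bibitem{iwa}
Henryk Iwaniec, \emph{Spectral methods of automorphic forms}, second ed., Graduate Studies in Mathematics, vol.~53, American Mathematical Society, Providence, RI, 2002.

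\bibitem{iwakow}
Henryk Iwaniec and Emmanuel Kowalski, \emph{Analytic number theory}, American Mathematical Society Colloquium Publications, vol.~53, American Mathematical Society, Providence, RI, 2004.

\bibitem{iwasar}
Henryk Iwaniec and Peter Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. (2) \textbf{141} (1995), 301--320.

\bibitem{jutmot}
Matti Jutila and Yoichi Motohashi, \emph{Uniform bound for Hecke $L$-functions}, Acta Math. \textbf{195} (2005), 61--115.

\bibitem{kha}
Rizwanur Khan, \emph{The average of $L^4$-norms of holomorphic cusp forms}, arXiv:1210.0740.

\bibitem{ki}
Haseo Ki, \emph{$L^4$-norms and sign changes of Maass forms}, Ann. of Math. (2), 2026.

\bibitem{kohzag}
Winfried Kohnen and Don Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. \textbf{64} (1981), 175--198.

\bibitem{lap}
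Erez Lapid, \emph{On the nonnegativity of Rankin--Selberg $L$-functions at the center of symmetry}, Int. Math. Res. Not. (2003), no.~2, 65--75.

\bibitem{liu}
Jinghai Liu, \emph{The fourth moment of holomorphic Hecke cusp forms in shorter intervals}, arXiv:2501.10971.

\bibitem{mar}
Simon Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. \textbf{165} (2016), no.~3, 463--508.

\bibitem{miy}
Toshitsune Miyake, \emph{Modular forms}, Springer-Verlag, Berlin, 1989.

\bibitem{mon}
Hugh Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conference Series in Mathematics, vol.~84, American Mathematical Society, Providence, RI, 1994.

\bibitem{pen}
Zhuangzhuang Peng, \emph{Zeros and central values of automorphic $L$-functions}, Ph.D. thesis, Princeton University, 2001.

\bibitem{ram}
Dinakar Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$}, Ann. of Math. (2) \textbf{152} (2000), 45--111.

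\bibitem{spi}
Florin Spinu, \emph{The $L^4$ norm of the Eisenstein series}, Ph.D. thesis, Princeton University, 2003.

\bibitem{thozam}
Jesse Thorner and Asif Zaman, \emph{An unconditional $GL_n$ large sieve}, Adv. Math. \textbf{378} (2021), 107529.

\bibitem{wat}
Thomas Watson, \emph{Rankin triple products and quantum chaos}, Ph.D. thesis, Princeton University, 2002.

\bibitem{xia}
Honggang Xia, \emph{On $L^\infty$ norms of holomorphic cusp forms}, J. Number Theory \textbf{124} (2007), 325--327.

\bibitem{you}
Matthew Young, \emph{Weyl-type hybrid subconvexity bounds for twisted $L$-functions and Heegner points on shrinking sets}, J. Eur. Math. Soc. \textbf{19} (2017), 1545--1576.

\bibitem{zen}
Peter Zenz, \emph{Sharp bound for the fourth moment of holomorphic Hecke cusp forms}, arXiv:2108.13868.

\bibitem{zhu}
Tengyou Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.

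\end{thebibliography}

\end{document}
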